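\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Prox}{\mathbf{P}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Gtau}[1]{G_{#1}^{\tau\text{-}\mathrm{top}}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfs}{\mathsf{s}}
\setlist[enumerate]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{The Ellis group of the universal minimal system, free groups and applications}
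\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the automorphism group $G$ of the universal minimal system of a countably infinite group $T$, which is the group underlying the Galois theory of minimal systems. We show that there is a single group $\bbG$ such that $G\cong \FC(T)\rtimes\bbG$ for every $T$, where $\FC(T)$ is the FC-center of $T$. We prove that every countable subgroup of $\bbG$ is free, and that under the continuum hypothesis $\bbG$ itself is not. In particular, a countable group embeds in the smallest ideal of $\beta\N$ if and only if it is free or the product of $\Z$ with a free group. We also answer the questions of \'Alvarez and Donoso on the commutator subgroups of $G$ and the regionally proximal relations.
\end{abstract}

\maketitle

\section{Introduction}

A topological dynamical system $(X,T)$ consists of a group $T$ acting by homeomorphisms on a compact Hausdorff space $X$. In this paper $T$ is countably infinite, and it need not be abelian. All minimal systems of $T$ are factors of one of them, the universal minimal system $M$. Its automorphism group $G=G(T)$ plays the role of an absolute Galois group. Each pointed minimal system determines a subgroup of $G$, called its Ellis group, and much of the structure theory of minimal systems is proved by working with these subgroups \cite{Ellis,EGS,Auslander}.

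This theory has recently been extended to nilsystems. The maximal pro-nilfactors of a minimal $\Z$-system are its quotients by the relations $\RP^{[d]}$ of Host, Kra and Maass \cite{HKM,SY}. \'Alvarez and Donoso \cite{AD} expressed these relations through a topological lower central series of $G$ together with a further normal subgroup $D$, and they asked how much dynamics the commutators of $G$ detect by themselves. \'Alvarez \cite{Alvarez} later gave a description of $\RP^{[d]}$ inside $G$ for all abelian actions.

These results translate dynamics into statements about $G$, but they do not say what kind of group $G$ is. For $T=\Z$, the group $G$ is also the maximal subgroup of the smallest ideal of $\beta\N$. Hindman and Pym \cite{HP} proved that it contains a free group on $2^{\mathfrak c}$ generators, and a theorem of Zelenyuk \cite{Zel97} implies that it has no torsion. For general $T$, Glasner, Tsankov, Weiss and Zucker \cite{GTWZ} showed that the topological space $M$ does not depend on $T$. To our knowledge, the countable subgroups of $G$ had not been classified for any infinite $T$, and the dependence of $G$ on $T$ was unknown.

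Our first result is that $G$ hardly depends on $T$. We write $\FC(T)$ for the subgroup of elements of $T$ with a finite conjugacy class, and $\bbG$ for the Ellis group of the dyadic odometer. Throughout, isomorphisms are isomorphisms of abstract groups.

\begin{theorem*}[Theorems \ref{thm:metric} and \ref{thm:decomposition}]
Let $T$ be a countably infinite group. Then
\[
G(T)\cong \FC(T)\rtimes \bbG .
\]
In particular, $G(T)\cong T\times\bbG$ if $T$ is abelian, and $G(T)\cong\bbG$ if $\FC(T)$ is trivial. Moreover, the Ellis group of every free minimal metric system of $T$ is isomorphic to $\bbG$.
\end{theorem*}

For example, the universal minimal systems of the free group of rank two, of $\mathrm{SL}_3(\Z)$ and of the group of finitary permutations of $\N$ have isomorphic automorphism groups. Our main result describes $\bbG$.

\begin{theorem*}[Theorems \ref{thm:free} and \ref{thm:CH}]
Every countable subgroup of $\bbG$ is free. Under the continuum hypothesis, $\bbG$ has a subgroup of cardinality $\aleph_1$ that is not free.
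\end{theorem*}

The second statement shows that the first is the best one provable in ZFC. We do not know whether it is consistent that $\bbG$ is free. The situation for metric systems is very different, since every countable group acts faithfully by automorphisms on some minimal Cantor system of $T$ \cite{Zucker}. There is a parallel with free profinite monoids, whose closed subgroups are projective \cite{RS} and whose minimal ideals have free profinite maximal subgroups \cite{Steinberg}. In that setting one solves embedding problems with finite kernel. Here we have to solve them with an arbitrary countable kernel.

\subsection{Applications}

\subsubsection*{Groups of ultrafilters}
A countable group embeds in the smallest ideal of $\beta\N$ if and only if it is isomorphic to $F$ or to $\Z\times F$ with $F$ free (Corollary \ref{cor:subgroups}). For instance, this ideal contains no copy of $\mathbb Q$ or of $\Z[1/2]$.

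\subsubsection*{Commutators and regionally proximal relations}
For every countably infinite abelian group, we show that $G$ can be abelian on a minimal system that is not a proximal extension of any distal system. This gives negative answers to \cite[Questions 3.13 and 4.9]{AD} and to two further questions raised in the text of that paper (Theorem \ref{thm:questions}). For $T=\Z$, the classical doubly minimal systems \cite{FKS,Weiss} already serve as examples. We also show that the abstract lower central series of $G$ has trivial intersection when $T$ is abelian.

\subsection{Methods}
To prove that a countable group $\Gamma\le \bbG$ is free, we take a surjection from a free group $F$ onto $\Gamma$, with kernel $N$. We then produce an action of $F$ whose restriction to $N$ is simply transitive, so that a point stabilizer is a copy of $\Gamma$ inside $F$. The action comes from two constructions. The first is a cocycle that transports $\Gamma$ into the Stone--\v Cech compactification of any countable extension of $\Gamma$. It is in the spirit of generic hyperfiniteness \cite{SWW} and of Zelenyuk's local homomorphisms \cite{Zel11}. The second is a space of colorings with many marker automorphisms, as in \cite{BLR}.

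The decomposition of $G(T)$ rests on a free minimal system whose only minimal self-joinings come from $\FC(T)$. We build it by iterating the random packing method of Frisch, Tamuz and Vahidi Ferdowsi \cite{FTV}. The subgroup that is not free is modeled on Higman's almost free groups \cite{Higman}.

\section{Background}

\subsection{Topological dynamical systems}
A system $(X,T)$ is \emph{metric} if $X$ is metrizable, \emph{minimal} if all orbits are dense, and \emph{free} if no $t\neq1$ has a fixed point. A point is \emph{minimal} if its orbit closure is minimal. Products carry the diagonal action. A pair $(x,x')$ is \emph{proximal} if its orbit closure meets the diagonal, and $\Prox(X)$ is the set of proximal pairs. An \emph{automorphism} is a homeomorphism commuting with $T$. The \emph{graph} of a map $h\colon X\to X$ is $\{(x,hx):x\in X\}$.

\subsection{The universal system}
The facts in this subsection can be found in \cite{Auslander} and \cite[Chapters 1--4]{HS}. The space $\beta T$ of ultrafilters on $T$ is a semigroup under
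\[
pq=\lim_{s\to p}\lim_{t\to q}st .
\]
It acts on every system by $px=\lim_{t\to p}tx$. This action commutes with factor maps and automorphisms, and $\beta Tx=\overline{Tx}$. A property holds for \emph{$p$-almost every} $t$ if the set of $t$ satisfying it belongs to $p$.

Fix a minimal left ideal $M$ of $\beta T$. It is the universal minimal system. Let $J(M)$ be its set of idempotents, fix $u\in J(M)$, and put $G=uM$. For $v\in J(M)$ and $p\in M$ we have $pv=p$, the set $vM$ is a group with identity $v$, and $g\mapsto ug$ is an isomorphism from $vM$ onto $G$. The automorphisms of $M$ are exactly the maps $p\mapsto pg$ with $g\in G$. A point of a system is minimal if and only if it is fixed by some $v\in J(M)$. If $X$ is minimal, then $G$ acts transitively on $uX$, and the \emph{Ellis group} of $X$ at $x_0\in uX$ is
\[
\GG(X,x_0)=\{g\in G: gx_0=x_0\}.
\]
Different base points give conjugate groups.

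Let $\Sigma$ be a closed subsemigroup of $\beta T$. An idempotent $v\in\Sigma$ lies in the smallest ideal of $\Sigma$ if and only if $v\Sigma v$ is a group. All these groups are isomorphic, and we call any of them the \emph{structure group} of $\Sigma$. It depends only on the abstract semigroup $\Sigma$.

\begin{lemma}\label{lem:structure}
Let $X$ be minimal and $x\in X$. The structure group of $\Sigma(x)=\{p\in\beta T:px=x\}$ is isomorphic to the Ellis group of $X$.
\end{lemma}

\begin{proof}
Take $v\in J(M)$ with $vx=x$. Then $v\Sigma(x)v=\{g\in vM:gx=x\}$ is a group, and $g\mapsto ug$ maps it isomorphically onto $\GG(X,ux)$.
\end{proof}

Let $\Gamma$ be a countable subgroup of $G$. A factor map $\pi\colon M\to Z$ is \emph{adapted} to $\Gamma$ if $Z$ is metric and zero-dimensional, the right action of $\Gamma$ descends to $Z$, and $\pi$ is injective on the countable set $T\Gamma$. To obtain one, take the Stone space of a countable Boolean algebra of clopen subsets of $M$ that separates the points of $T\Gamma$ and is invariant under $T$ and $\Gamma$. The algebra can be chosen to contain any countable family of clopen sets.

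\subsection{Subshifts and colorings}\label{sec:colorings}
A countable group $F$ acts on configurations $x\colon F\to\mathsf A$, with $\mathsf A$ finite, by $(fx)(a)=x(f^{-1}a)$. A \emph{subshift} is a nonempty closed invariant set of configurations. Subsets of $F$ are identified with configurations with values in $\{0,1\}$.

Let $E\subseteq F$ be finite with $1\in E$. Two sets $Q,Q'\subseteq F$ are \emph{$E$-apart} if $QE\cap Q'E=\emptyset$. A subshift $X$ is \emph{$E$-irreducible} if, for every family of pairwise $E$-apart sets $Q_i$ and all $x_i\in X$, some $x\in X$ agrees with $x_i$ on $Q_i$ for every $i$. It is \emph{strongly irreducible} if this holds for some $E$. Finite products of strongly irreducible subshifts are strongly irreducible.

For $n\in F\setminus\{1\}$, let
\[
\Col_n=\{c\colon F\to\{0,1,2\} : c(a)\neq c(an)\text{ for all }a\in F\}.
\]
The graph with edges $\{a,an\}$ has degree at most two, so every proper partial coloring extends to an element of $\Col_n$. Hence $\Col_n$ is a $\{1,n,n^{-1}\}$-irreducible subshift. The element $n$ has no fixed point in it, because $(nc)(n)=c(1)\neq c(n)$. Taking $F=T$, we recover the fact that $T$ acts freely on $M$.

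\section{Independence of the acting group}

\subsection{Ellis groups of free metric systems}
We use the following theorem of Sullivan, Weiss and Wright.

\begin{theorem}[{\cite[Theorem 1.8]{SWW}}]\label{thm:SWW}
For $i=1,2$, let $T_i$ be a countable group of homeomorphisms of a perfect Polish space $X_i$, with a dense orbit. Then there are invariant dense $G_\delta$ sets $Y_i\subseteq X_i$ and a homeomorphism $\phi\colon Y_1\to Y_2$ that maps $T_1$-orbits onto $T_2$-orbits.
\end{theorem}

The next result is a short consequence. It is closely related to Zelenyuk's local isomorphism theorem for countable left topological groups \cite{Zel11}.

\begin{theorem}\label{thm:metric}
All free minimal metric systems of all countably infinite groups have isomorphic Ellis groups.
\end{theorem}

\begin{proof}
Let $(X_1,T_1)$ and $(X_2,T_2)$ be two such systems. They are infinite and minimal, hence perfect. Take $\phi\colon Y_1\to Y_2$ from Theorem \ref{thm:SWW}. For $s\in T_1$, the closed subsets $\{x\in Y_1:\phi(sx)=s'\phi(x)\}$, $s'\in T_2$, cover $Y_1$. By Baire's theorem, the union of their interiors is dense in $Y_1$. Choose $x_1\in Y_1$ lying in this union for every $s$, and put $x_2=\phi(x_1)$.

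By freeness, the formula $\phi(tx_1)=\alpha(t)x_2$ defines a bijection $\alpha\colon T_1\to T_2$. For each $s$, we have $\alpha(st)=\alpha(s)\alpha(t)$ whenever $tx_1$ is close enough to $x_1$. Extend $\alpha$ to a homeomorphism $\beta T_1\to\beta T_2$. It maps $\Sigma(x_1)$ onto $\Sigma(x_2)$, since $\phi$ is a homeomorphism. For $q\in\Sigma(x_1)$ we get $\alpha(sq)=\alpha(s)\alpha(q)$, and letting $s\to p$ gives $\alpha(pq)=\alpha(p)\alpha(q)$. Thus $\Sigma(x_1)\cong\Sigma(x_2)$, and Lemma \ref{lem:structure} applies.
\end{proof}

\begin{definition}
We denote this common group by $\bbG$.
\end{definition}

\subsection{Systems with few minimal self-joinings}
We now look for a free minimal metric system whose Ellis group is as large as possible.

\begin{theorem}\label{thm:rigid}
Every countably infinite group $T$ has a free minimal metric system $X$ such that every minimal point $(x,x')$ of $X\times X$ satisfies $x'\in\FC(T)x$.
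\end{theorem}

For $T=\Z$ one may take a doubly minimal system \cite{Weiss}, and stronger forms of double minimality for groups are studied in \cite{BDP}. When $\FC(T)$ is trivial, the theorem asserts the existence of a free minimal proximal metric system, which is \cite[Theorem 1.5]{GTWZ}. The next two statements adapt \cite{FTV} to groups with finite conjugacy classes. The new point comes afterwards, where we prevent the exceptional set $K$ from growing under iteration.

\begin{lemma}\label{lem:random}
Let $R\subseteq T$ be finite and symmetric with $1\in R$, and let $K$ be the set of elements whose conjugacy class is contained in $R^2$. For every finite $V\subseteq T$ there are a finite symmetric set $S\supseteq R\cup V$ and sets $P,P'\subseteq T\setminus VR$ with the following properties.
\begin{enumerate}
\item If $a\ne a'$ both lie in $P$, or both lie in $P'$, then $a^{-1}a'\notin R$.
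\item If $g,h\in S^6$ and $h^{-1}g\notin K$, then $ga,ha\in P$ for some $a\in S$.
\item If $g\in S^6$, then $ga\in P$ and $a\in P'$ for some $a\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R^2$ is finite, there is a finite set $S_0\ni 1$ such that every $c\notin K$ satisfies $s^{-1}cs\notin R^2$ for some $s\in S_0$. Let $S_1$ be a large finite set, and let $S$ be the smallest symmetric set containing $S_1S_0\cup R\cup V$. Then $|S|\le 2|S_0||S_1|+|R|+2|V|$.

Assign independent fair bits to the elements of $T$. Let $P$ be the set of $a\notin VR$ that have bit $1$ while all other elements of $aR$ have bit $0$. Let $P'$ be an independent copy of $P$. Property (1) always holds. For $a\notin VR$, the event $a\in P$ depends only on the bits in $aR$ and has probability $\delta=2^{-|R|}$.

Fix $g,h$ with $c=h^{-1}g\notin K$. As $K$ is invariant under conjugation, each set $a_1S_0$ with $a_1\in S_1$ contains an element $a$ such that $a^{-1}ca\notin R^2$, that is, $gaR\cap haR=\emptyset$. So $S$ has at least $|S_1|/|S_0|$ such elements. Discard those for which $ga$ or $ha$ lies in $VR$. Each set $gaR\cup haR$ meets at most $4|R|^2$ sets of the same form. Hence, when $S_1$ is large, we can select at least $\eta|S|$ of the remaining elements so that these sets are pairwise disjoint, where $\eta>0$ does not depend on $S_1$, $g$ or $h$. By independence, (2) fails for $(g,h)$ with probability at most $(1-\delta^2)^{\eta|S|}$.

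For (3), select elements $a\in S$ with $a,ga\notin VR$ and with the sets $aR$ pairwise disjoint. After decreasing $\eta$, this gives the same bound for each $g$. The total probability of failure is at most $(|S|^{12}+|S|^6)(1-\delta^2)^{\eta|S|}$, which is less than $1$ for large $S_1$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $X$ be a strongly irreducible subshift over $T$ and let $B\subseteq T$ be finite. There is a finite symmetric set $K\subseteq\FC(T)$, containing $1$, with the following property. For every finite $V\subseteq T$ and every $\omega\in X$ there is a strongly irreducible subshift $X^+$, whose points are triples $(x,\sfm,\sfs)$ with $x\in X$ and $\sfm,\sfs\subseteq T$, such that:
\begin{enumerate}
\item for every point of $X^+$, the set $\sfm\cup\sfs$ is nonempty, and $x$ agrees with $g\omega$ on $gV$ for each $g\in\sfm\cup\sfs$;
\item some point of $X^+$ has $\sfm=\{1\}$;
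\item if $(x,\sfm,\sfs),(x',\sfm',\sfs')\in X^+$ and $x,x'$ do not agree on any set $aB$, then for every $g\in\sfm$ there is $c\in K$ with $gc\in\sfm'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finite symmetric set $E\supseteq B\cup\{1\}$ such that $X$ is $E$-irreducible. Put $R=E^4$ and define $K$ as in Lemma \ref{lem:random}. Given $V$ and $\omega$, take $S,P,P'$ from that lemma. The set $V$ and the sets $aB$, $a\in P$, are pairwise $E$-apart. So there is $w\in X$ that agrees with $\omega$ on $V$ and with $a\omega$ on $aB$ for every $a\in P$. Define $w'\in X$ in the same way from $P'$.

Given $\sfm,\sfs\subseteq T$, call $gS^8$, $g\in\sfm$, the \emph{large blocks} and $gS^2$, $g\in\sfs$, the \emph{small blocks}. The element $g$ is the \emph{center} of its block. We say that $(\sfm,\sfs)$ is a \emph{packing} if $\sfm\cap\sfs=\emptyset$ and blocks with distinct centers are $E$-apart. A packing is \emph{saturated} if, for every $g\in T$, some block is not $E$-apart from $gS^2$. Such a block meets $gS^4$. Any packing can be saturated by adding small blocks.

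Let $X^+$ be the set of $(x,\sfm,\sfs)$ such that $(\sfm,\sfs)$ is a saturated packing and $x\in X$ agrees with $gw$ on each large block $gS^8$ and with $gw'$ on each small block $gS^2$. This set is closed and invariant, and (1) holds. By the irreducibility of $X$, every saturated packing occurs in $X^+$, which gives (2).

We check that $X^+$ is $S^{25}$-irreducible. Let the sets $Q_i$ be pairwise $S^{25}$-apart and let $\xi_i=(x_i,\sfm_i,\sfs_i)\in X^+$. Keep the blocks of $\xi_i$ that meet $Q_iS^8$, and let $Q_i'\subseteq Q_iS^{24}$ be their union together with $Q_i$. The kept blocks form a packing, which we saturate by adding small blocks. An added block $gS^2$ is $E$-apart from each $Q_i$. Indeed, otherwise $g\in Q_iS^4$, and a block of $\xi_i$ that is not $E$-apart from $gS^2$ would meet $Q_iS^8$ and would have been kept. Thus the sets $Q_i'$ and the added blocks are pairwise $E$-apart. Choose $x\in X$ that agrees with $x_i$ on $Q_i'$ and with $gw'$ on each added block $gS^2$. Together with the new packing, it gives a point of $X^+$ that agrees with $\xi_i$ on $Q_i$ for all $i$.

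To prove (3), we may translate and assume that $g=1\in\sfm$. Some block of $(\sfm',\sfs')$ meets $S^4$. Let $h$ be its center. If the block is small, then $h\in S^6$, and there is $a\in S$ with $ha\in P$ and $a\in P'$. Both $x$ and $x'$ then agree with $ha\omega$ on $haB\subseteq S^8\cap hS^2$, which is excluded.

So the block is large. Since $hS^8$ meets $S^4$, there are $g_1,g_2\in S^6$ with $g_1=hg_2$. If $h\notin K$, then $g_2^{-1}g_1=g_2^{-1}hg_2\notin K$, and there is $a\in S$ with $g_1a,g_2a\in P$. Both $x$ and $x'$ then agree with $g_1a\omega$ on $g_1aB\subseteq S^8\cap hS^8$, which is again excluded. Hence $h\in K\cap\sfm'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Enumerate $T\setminus\{1\}$ as $t_1,t_2,\dots$, and let $B_1\subseteq B_2\subseteq\cdots$ be finite sets with union $T$. Let $X_0$ be the one-point subshift and let $K_0=\{1\}$. Given $X_{k-1}$, apply Proposition \ref{prop:step} to $X_{k-1}\times\Col_{t_k}$ and $B_k$, and call the resulting finite set $K_k$. Put $V_k=B_k\cup K_kK_{k-1}$ and choose $\omega_k\in X_{k-1}\times \Col_{t_k}$. When $k\ge2$, choose it so that its $X_{k-1}$-component has $\sfm=\{1\}$. Let $X_k=(X_{k-1}\times\Col_{t_k})^+$ be the subshift associated with $V_k$ and $\omega_k$.

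Let $X_\infty$ be the inverse limit of the coordinate projections $X_k\to X_{k-1}$. These maps need not be onto, but $X_\infty$ is a nonempty compact metric system. It is free because it maps into every $\Col_{t_k}$. For $x\in X_\infty$, let $\sfm_k(x)$ and $\sfs_k(x)$ be the two sets added at stage $k$. By Proposition \ref{prop:step}(1), for $k\geq2$,
\begin{equation}\label{eq:isolated}
\sfm_{k-1}(x)\cap gK_kK_{k-1}=\{g\}\qquad\text{for all }g\in\sfm_k(x)\cup\sfs_k(x).
\end{equation}
In particular, every $\sfm_k(x)$ is nonempty.

Let $(x,x')$ be a minimal point of $X_\infty\times X_\infty$ with $x\ne x'$. It is not proximal. So there is $k_0\geq1$ such that, for $k\ge k_0$, the $X_{k-1}$-components of $x$ and $x'$ do not agree on any set $aB_k$. By Proposition \ref{prop:step}(3), for every $k\geq k_0$ and $g\in\sfm_k(x)$ there is $c\in K_k$ with $gc\in\sfm_k(x')$.

We claim that every such $c$ belongs to $K_{k_0}$. This is clear for $k=k_0$. If $k>k_0$, then $g\in\sfm_{k-1}(x)$ by \eqref{eq:isolated}, so $gc'\in\sfm_{k-1}(x')$ for some $c'\in K_{k-1}$. Since $gc'\in gcK_kK_{k-1}$, applying \eqref{eq:isolated} to $x'$ and $gc$ gives $c'=c$. The claim follows by induction.

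Therefore there is one $c\in K_{k_0}$ such that, for infinitely many $k$, some $g_k\in\sfm_k(x)$ has $g_kc\in\sfm_k(x')$. For these $k$, the $X_{k-1}$-components of $g_k^{-1}x$ and $c^{-1}g_k^{-1}x'$ agree on $B_k$, by Proposition \ref{prop:step}(1). Hence the orbit closure of $(x,x')$ meets the graph of $c$. The union of the graphs of the finitely many conjugates of $c$ is closed and invariant, so it contains the minimal point $(x,x')$. Any minimal subsystem $X$ of $X_\infty$ now has the required properties.
\end{proof}

\subsection{Decomposition of $G$}

\begin{theorem}\label{thm:decomposition}
Let $X$ be as in Theorem \ref{thm:rigid}, let $x_0\in uX$ and put $A=\GG(X,x_0)$. Then $c\mapsto cu$ embeds $\FC(T)$ as a normal subgroup of $G$, we have $uX=\FC(T)x_0$, and
\[
G=\FC(T)u\rtimes A\cong\FC(T)\rtimes\bbG .
\]
If $T$ is abelian, the product is direct.
\end{theorem}

\begin{proof}
Let $c\in\FC(T)$. Its centralizer contains a normal subgroup of finite index. This subgroup belongs to $u$, since the image of $u$ in the finite quotient is an idempotent. Hence $uc=cu$, and $c\mapsto cu$ is a homomorphism into $G$. Given $g\in G$, there is a conjugate $c'$ of $c$ such that $tct^{-1}=c'$ for $g$-almost every $t$. Then $gc=c'g$, so $g(cu)=(c'u)g$. Thus $\FC(T)u$ is normal, and it is central if $T$ is abelian.

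Since $X$ is free and $cux_0=cx_0$, we have $cu\notin A$ for $c\neq1$. For $g\in G$, the pair $(x_0,gx_0)$ is fixed by $u$ and is therefore minimal. So $gx_0=cx_0$ for some $c\in\FC(T)$, and $g\in cuA$. Finally, $A\cong\bbG$ by Theorem \ref{thm:metric}.
\end{proof}

\section{Freeness of countable subgroups}\label{sec:free}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:free}
Let $\Gamma$ be a countable subgroup of $G$ with $\Gamma\cap Tu=\{u\}$. Then $\Gamma$ is free. In particular, every countable subgroup of $\bbG$ is free.
\end{theorem}

The second statement follows from the first, because the Ellis group of a free system meets $Tu$ only in $u$.

Fix $\Gamma$ as in the theorem and a factor map $\pi\colon M\to Z$ adapted to it, and put $z_0=\pi(u)$. The group $\Lambda=T\times\Gamma$ acts on $Z$ by
\[
(t,\gamma)z=tz\gamma^{-1}.
\]
If $(t,\gamma)$ fixes $z_0$, then $t\gamma^{-1}=u$, because $\pi$ is injective on $T\Gamma$. This gives $tu=\gamma$, so $\gamma=u$ and $t=1$. Hence $\Lambda$ acts simply transitively on $\Omega=\Lambda z_0$, which we equip with the topology induced by $Z$. The system $Z$ is infinite and minimal, so $z_0$ is not isolated in $Tz_0$. Define $\kappa\colon\Omega\to\Gamma$ by $\kappa((t,\gamma)z_0)=\gamma$.

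\subsection{Lifting to extensions of $\Gamma$}
In this subsection, $\rho\colon W\to\Gamma$ is a surjective homomorphism from a countable group, and $L$ is its kernel.

\begin{lemma}\label{lem:cocycle}
There is a map $b\colon\Omega\to W$ with $b(z_0)=1$ and $\rho\circ b=\kappa$ such that:
\begin{enumerate}
\item for every $\lambda\in\Lambda$, the map $z\mapsto b(\lambda z)b(z)^{-1}$ is locally constant on $\Omega$;
\item for every $\ell\in L$ and every neighborhood $U$ of $z_0$, there is $t\in T$ with $tz_0\in U$ and $b(tz_0)=\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct clopen neighborhoods $\Omega=U_0\supseteq U_1\supseteq\cdots$ of $z_0$ in $\Omega$. At step $k$ we choose, in a way specified below, a point $z_k=\lambda_kz_0\in U_{k-1}\setminus\{z_0\}$ and an element $w_k\in W$ with $\rho(w_k)=\kappa(z_k)$. Take a clopen neighborhood $O_k$ of $z_k$ such that $O_k$ and $\lambda_k^{-1}O_k$ are disjoint subsets of $U_{k-1}$, and put $U_k=U_{k-1}\setminus O_k$. Define $r_k\colon U_{k-1}\to U_k$ and $a_k\colon U_{k-1}\to W$ by
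\[
(r_k(z),a_k(z))=
\begin{cases}
(\lambda_k^{-1}z,\,w_k) & \text{if } z\in O_k,\\
(z,\,1) & \text{if } z\in U_k.
\end{cases}
\]
Let $R_0$ be the identity of $\Omega$, and put
\[
R_k=r_k\circ R_{k-1},\qquad b_k(z)=a_1(R_0z)\,a_2(R_1z)\cdots a_k(R_{k-1}z).
\]
Near each point, $R_k$ coincides with an element of $\Lambda$ and $b_k$ is constant. On $U_k$, the map $R_k$ is the identity and $b_k=1$. By induction, $\kappa(z)=\rho(b_k(z))\kappa(R_kz)$.

Fix enumerations of $\Omega$ and of $\N\times L$, and a metric on $Z$. For odd $k$, let $z$ be the first point with $R_{k-1}z\neq z_0$, put $z_k=R_{k-1}z$, and take any admissible $w_k$. Then $R_kz=z_0$. For even $k$, let $(j,\ell)$ be the next pair in $\N\times L$. Choose $z_k\in Tz_0\cap U_{k-1}$ different from $z_0$ and within distance $2^{-j}$ of it, and put $w_k=\ell$.

By the odd steps, every $z$ satisfies $R_kz=z_0$ for all large $k$. Thus $b_k(z)$ is eventually constant, and we call its final value $b(z)$. We have $b(z_0)=1$, $\rho\circ b=\kappa$ and
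\begin{equation}\label{eq:b}
b(z)=b_k(z)\,b(R_kz)\qquad\text{for all }z\text{ and }k.
\end{equation}
Since $b(z_k)=w_k$, the even steps give (2).

For (1), fix $\lambda$ and $z$, and take $k$ with $R_kz=R_k(\lambda z)=z_0$. Near $z$, the maps $R_k$ and $R_k\circ\lambda$ coincide with two elements of $\Lambda$. These elements agree at $z$, so they are equal. Hence $R_k(\lambda z')=R_kz'$ for $z'$ near $z$. For such $z'$, \eqref{eq:b} gives $b(\lambda z')b(z')^{-1}=b_k(\lambda z')b_k(z')^{-1}$, which is locally constant.
\end{proof}

For $\gamma\in\Gamma$, consider the closed set
\[
\Sigma_\gamma=\{p\in\beta T: pz_0=z_0\gamma\}.
\]
These sets are pairwise disjoint, $\gamma\in\Sigma_\gamma$, and $\Sigma_\gamma\Sigma_\delta\subseteq\Sigma_{\gamma\delta}$. Their union $\Sigma$ is therefore a semigroup containing $\Gamma$. Also, $G\cap\Sigma$ is a group, and $u\Sigma_uu=\GG(Z,z_0)$.

\begin{proposition}\label{prop:lift}
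There is a semigroup homomorphism $\Phi\colon\Sigma\to\beta W$ such that:
\begin{enumerate}
\item $\Phi(\Sigma_\gamma)\subseteq\overline{\rho^{-1}(\gamma)}$ for every $\gamma\in\Gamma$;
\item $\Phi(\Sigma_u)=\overline L=\beta L$;
\item in any system $(Y,L)$, every point fixed by $\Phi(u)$ is minimal.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $b$ from Lemma \ref{lem:cocycle}. Define a continuous map $\Psi\colon\beta T\to\overline L$ by $\Psi(p)=\lim_{t\to p}b(tz_0)$, and put
\[
\Phi(p)=b(z_0\gamma)^{-1}\Psi(p)\qquad\text{for }p\in\Sigma_\gamma .
\]
Since $\kappa(z_0\gamma)=\gamma^{-1}$, property (1) holds.

Let $p\in\Sigma_\gamma$ and $q\in\Sigma_\delta$, and fix $s\in T$. As $t\to q$, the points $tz_0$ converge to $z_0\delta$. By Lemma \ref{lem:cocycle}(1) with $\lambda=(s,u)$,
\[
b(stz_0)=b(sz_0\delta)\,b(z_0\delta)^{-1}\,b(tz_0)\qquad\text{for $q$-almost every }t.
\]
Hence $\Psi(sq)=b(sz_0\delta)\Phi(q)$. As $s\to p$, the points $sz_0$ converge to $z_0\gamma$. The same lemma with $\lambda=(1,\delta^{-1})$ gives
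\[
b(sz_0\delta)=b(z_0\gamma\delta)\,b(z_0\gamma)^{-1}\,b(sz_0)\qquad\text{for $p$-almost every }s.
\]
Right multiplication by $\Phi(q)$ is continuous, so $\Psi(pq)=b(z_0\gamma\delta)\Phi(p)\Phi(q)$. This says that $\Phi(pq)=\Phi(p)\Phi(q)$.

Given $\ell\in L$, Lemma \ref{lem:cocycle}(2) provides $t_j\in T$ with $t_jz_0\to z_0$ and $b(t_jz_0)=\ell$. A cluster point $p$ of $(t_j)$ lies in $\Sigma_u$ and satisfies $\Phi(p)=\ell$. The set $\Phi(\Sigma_u)=\Psi(\Sigma_u)$ is compact, so (2) follows.

Finally, let $\Phi(u)y=y$ and $y'\in\overline{Ly}$. By (2), $y'=\Phi(p)y$ for some $p\in\Sigma_u$. Let $g$ be the inverse of $upu$ in the group $\GG(Z,z_0)\subseteq\Sigma_u$. Then $\Phi(g)y'=\Phi(gupu)y=y$. Thus $y\in\overline{Ly'}$, which proves (3).
\end{proof}

\subsection{A space of colorings}

\begin{proposition}\label{prop:colorings}
Let $N$ be a nontrivial normal subgroup of a countable group $F$. There are a metric system $(Y,F)$ and a countable group $L$ of homeomorphisms of $Y$ such that:
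\begin{enumerate}
\item $N$ acts freely on $Y$;
\item $L$ commutes with $N$ and is normalized by $F$;
\item every minimal point $(y,y')$ of $(Y\times Y,L)$ satisfies $y'\in Ny$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n_1,n_2,\dots$ list every element of $N\setminus\{1\}$ infinitely often, and let $Y=\prod_{i\geq1}\Col_{n_i}$, with colorings defined on $F$. Property (1) holds by Section \ref{sec:colorings}.

Let $y,y'\in Y$ with $y'\notin Ny$, let $k\geq1$, and let $B\subseteq F$ be finite. We construct a homeomorphism $h$, commuting with $N$, such that the first $k$ colorings of $hy$ and $hy'$ agree on $B$. Put
\[
E=\{1,n_1^{\pm1},\dots,n_k^{\pm1}\},\qquad B'=BE^2,\qquad Q=N\cap B'B'^{-1}.
\]
Choose a clopen neighborhood $U$ of $y$ such that $aU\cap U=\emptyset$ for $a\in Q\setminus\{1\}$ and $y'\notin QU$. Membership in $U$ depends on finitely many of the colorings. Pick distinct indices $j_1,\dots,j_k>k$, none of them among those, with $n_{j_i}=n_i$. Write $Y=Y_1\times C$, where $C$ is the product of the factors with indices $j_1,\dots,j_k$. Then $U=U_1\times C$, and we write $y=(y_1,c)$ and $y'=(y_1',c')$.

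Extending proper partial colorings, we find $\tilde c\in C$ that agrees with $c'$ on $B$ and with $c$ outside $BE$. Let $\vartheta$ be the involution of $C$ that exchanges the patterns $c|_{B'}$ and $\tilde c|_{B'}$ at the position $B'$. It changes nothing outside $B'$, and it fixes the points showing neither pattern there. It preserves $C$ because the two patterns differ only on $BE$, and all neighbors of $BE$ lie in $B'$.

For $z\in Y_1$, the sets $aB'$ with $a\in N$ and $z\in aU_1$ are pairwise disjoint, by the choice of $U$. The map $a\vartheta a^{-1}$ reads and changes only the colors on $aB'$. So we can apply all these maps simultaneously and define
\[
h_0(z,e)=\Bigl(z,\ \Bigl(\prod_{a\in N,\ z\in aU_1}a\vartheta a^{-1}\Bigr)e\Bigr),\qquad (z,e)\in Y_1\times C.
\]
Every edge with a recolored endpoint lies within one of the sets $aB'$, so $h_0$ maps $Y$ to itself. It is an involution commuting with $N$. It is continuous, since each color of the image depends on finitely many colors of $(z,e)$.

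The $C$-component of $h_0y$ agrees with $\tilde c$, and hence with $c'$, on $B$. The $C$-component of $h_0y'$ also agrees with $c'$ on $B$. Indeed, if $a\in N$ and $aB'$ meets $B$, then $a\in Q$, so $y'\notin aU$. Let $h$ be $h_0$ followed by the exchange of the $i$th and $j_i$th factors for all $i\le k$. It has the required property.

Each such $h$ is determined by a clopen set and finitely many finite data, so only countably many arise. Let $L$ be generated by their conjugates under $F$. As $N$ is normal, (2) holds. By construction, every pair $(y,y')$ with $y'\notin Ny$ is proximal for $L$. A minimal proximal pair lies on the diagonal, so (3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}
Let $\theta\colon F\to\Gamma$ be a surjective homomorphism from a countable free group, with kernel $N$. We may assume that $N$ is nontrivial. Take $Y$ and $L$ from Proposition \ref{prop:colorings}. Since $N$ commutes with $L$, the conjugation action of $F$ on $L$ factors through $\Gamma$. Form $W=L\rtimes\Gamma$, with product
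\[
(\ell,\theta(f))\,(\ell',\theta(f'))=(\ell f\ell'f^{-1},\theta(ff')),
\]
and apply Proposition \ref{prop:lift} to the projection $W\to\Gamma$. For each $\gamma\in\Gamma$, we obtain an ultrafilter $\Phi(\gamma)$ concentrated on $L\times\{\gamma\}$.

For $f\in F$ with $\theta(f)=\gamma$, define a map $\hat f\colon Y\to Y$, in general discontinuous, by
\[
\hat f(y)=\lim_{(\ell,\gamma)\to\Phi(\gamma)}\ell fy .
\]
If $\theta(f')=\gamma'$, then the continuity of each map $\ell f$ gives
\[
\hat f(\widehat{f'}(y))=\lim_{(\ell,\gamma)\to\Phi(\gamma)}\ \lim_{(\ell',\gamma')\to\Phi(\gamma')}(\ell f\ell'f^{-1})\,ff'y=\widehat{ff'}(y),
\]
where the last equality uses $\Phi(\gamma)\Phi(\gamma')=\Phi(\gamma\gamma')$. The map $\hat1$ is the action of the idempotent $\Phi(u)\in\beta L$. Hence $f\mapsto\hat f$ defines an action of $F$ on the nonempty set $Y_0=\Phi(u)Y$.

For $n\in N$ and $y\in Y_0$ we have $\hat n(y)=\Phi(u)ny=n\Phi(u)y=ny$. So $N$ acts freely on $Y_0$. If $y,y'\in Y_0$, then $(y,y')$ is fixed by $\Phi(u)$, and it is minimal for $L$ by Proposition \ref{prop:lift}(3). Proposition \ref{prop:colorings}(3) now gives $y'\in Ny$. Thus $N$ acts simply transitively on $Y_0$.

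Let $F_0$ be the stabilizer in $F$ of a point of $Y_0$. Then $F_0\cap N=\{1\}$ and $NF_0=F$, so $\theta$ restricts to an isomorphism from $F_0$ onto $\Gamma$. By the Nielsen--Schreier theorem, $\Gamma$ is free. \qed

\section{Uncountable subgroups}

We now show that Theorem \ref{thm:free} cannot be extended in ZFC to larger subgroups. In this section $T$ is the free group of rank two. By Theorem \ref{thm:decomposition}, $G\cong\bbG$ is the Ellis group of a free system, so $G\cap Tu=\{u\}$. The results of Section \ref{sec:free} therefore apply to every countable subgroup of $G$. All factors below come with a fixed factor map from $M$, and groups of automorphisms act on the right.

\begin{lemma}\label{lem:faithful}
Let a countable free group $F$ act by automorphisms on a zero-dimensional metric factor $X$ of $M$, and let $O\subseteq M$ be clopen. There is a zero-dimensional metric factor $X'$ with $M\to X'\to X$ such that $O$ is the preimage of a subset of $X'$ and the action of $F$ lifts to a faithful action by automorphisms on $X'$.
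\end{lemma}

\begin{proof}
Let $x_0\in X$ be the image of $u$ and let $(f_i)$ be a basis of $F$. Since $x_0f_i\in uX$, there is $g_i\in G$ with $g_ix_0=x_0f_i$. For any $a\in\GG(X,x_0)$, right multiplication by $g_ia$ on $M$ lifts $f_i$, because $pg_iax_0=(px_0)f_i$ for $p\in M$.

Let $\Gamma=\langle g_i\rangle$, and take an adapted factor $Z$ with $M\to Z\to X$. Apply Proposition \ref{prop:lift} to the projection $W=F\times\Gamma\to\Gamma$. The group $F$ embeds densely in its profinite completion $\widehat F$, and the map $W\to F\subseteq\widehat F$ extends to a continuous homomorphism $\beta W\to\widehat F$. Composing it with $\Phi$, we obtain a homomorphism $\chi\colon\Sigma\to\widehat F$ with $\chi(\Sigma_u)=\widehat F$. Since $\chi(u)=1$, the group $\GG(Z,z_0)=u\Sigma_uu$ is also mapped onto $\widehat F$.

Choose $a_i\in\GG(Z,z_0)\subseteq\GG(X,x_0)$ with $\chi(g_ia_i)=f_i$. The homomorphism $F\to G\cap\Sigma$ given by $f_i\mapsto g_ia_i$ is injective, since $\chi$ is a left inverse. Let $X'$ be a factor adapted to its image, whose algebra of clopen sets contains $O$ and the preimages of the clopen subsets of $X$.
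\end{proof}

\begin{theorem}\label{thm:CH}
Under the continuum hypothesis, $\bbG$ has a subgroup of cardinality $\aleph_1$ that is not free. In particular, $\bbG$ is then not free.
\end{theorem}

\begin{proof}
Since $M$ is separable, we can list its clopen subsets as $(O_\alpha)_{\alpha<\omega_1}$. We construct an increasing tower of zero-dimensional metric factors $X_\alpha$ of $M$ and an increasing chain of countable free groups $F_\alpha$, for $\alpha<\omega_1$, such that:
\begin{enumerate}
\item $F_\alpha$ acts faithfully by automorphisms on $X_\alpha$;
\item for $\beta<\alpha$, the group $F_{\beta+1}$ acts on $X_\beta$, and $X_\alpha\to X_\beta$ is equivariant for $F_{\beta+1}$;
\item if $\beta<\alpha$ is not a limit ordinal, then $F_\beta$ is a free factor of $F_\alpha$.
\end{enumerate}
Start with $X_0$ and $F_0$ trivial. At a successor stage $\alpha+1$, we first define $F_{\alpha+1}\supseteq F_\alpha$ and extend the action on $X_\alpha$ to it, as described below. We then obtain $X_{\alpha+1}$ from Lemma \ref{lem:faithful} with $O=O_\alpha$.

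If $\alpha$ is not a limit, put $F_{\alpha+1}=F_\alpha*\langle e_\alpha\rangle$ and let $e_\alpha$ act trivially on $X_\alpha$.

If $\alpha$ is a limit, let $X_\alpha=\varprojlim_{\beta<\alpha}X_\beta$ and $F_\alpha=\bigcup_{\beta<\alpha}F_\beta$. Choose nonlimit ordinals $\beta_0<\beta_1<\cdots$ with supremum $\alpha$, and put $a_n=e_{\beta_n}$. By (3), there are free groups $C_n$ with $F_{\beta_{n+1}}=F_{\beta_n}*\langle a_n\rangle*C_n$. Hence
\[
F_\alpha=C*\langle a_0,a_1,\dots\rangle,\qquad\text{where }C=F_{\beta_0}*C_0*C_1*\cdots,
\]
and the $a_n$ are a basis of the second factor. So $F_\alpha$ is free and satisfies (1)--(3). Let $F_{\alpha+1}$ be the free product of $C$ with the free group on $y_0,y_1,\dots$, and map $F_\alpha$ into it by fixing $C$ and imposing
\begin{equation}\label{eq:roots}
y_n=a_ny_{n+1}^2\qquad(n\geq0).
\end{equation}
For every $n$, the elements $a_0,\dots,a_{n-1},y_n,y_{n+1},\dots$ form a basis of $\langle y_0,y_1,\dots\rangle$. Thus the map is injective and each $F_{\beta_n}$ is a free factor of $F_{\alpha+1}$, which preserves (3).

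To extend the action on $X_\alpha$ to $F_{\alpha+1}$, we must solve \eqref{eq:roots} in the automorphism group of $X_\alpha$. By (2), every $a_n$ descends to every $X_{\beta_j}$, and it acts trivially there when $n\geq j$. So \eqref{eq:roots} has a unique solution on $X_{\beta_j}$ with $y_n=1$ for all $n\geq j$. These solutions are compatible as $j$ varies, and they define a solution on $X_\alpha=\varprojlim_j X_{\beta_j}$. This completes the construction.

Every clopen subset of $M$ comes from some $X_\alpha$, so $M=\varprojlim X_\alpha$. The group $F=\bigcup_\alpha F_\alpha$ has cardinality $\aleph_1$ and acts faithfully by automorphisms on $M$. Hence it embeds in $G$.

Suppose that $F$ has a basis. By closing off in countably many steps, we find a limit $\alpha<\omega_1$ such that $F_\alpha$ is generated by a subset of the basis. Then there is a retraction $r\colon F\to F_\alpha$. With the notation of stage $\alpha$, let $\nu_m\colon F_\alpha\to\Z$ be the exponent sum of $a_m$. From \eqref{eq:roots} we get
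\[
\nu_m(r(y_0))=2^m+2^k\nu_m(r(y_k))\qquad\text{for all }k>m.
\]
It follows that $\nu_m(r(y_0))=2^m$ for every $m$. This is impossible, since $r(y_0)$ involves only finitely many of the $a_m$.
\end{proof}

\begin{question}
Is it consistent with ZFC that $\bbG$ is free?
\end{question}

\section{Applications}

\subsection{Classification of countable subgroups}

\begin{corollary}\label{cor:subgroups}
Let $\Gamma$ be a countable group.
\begin{enumerate}
\item If $\FC(T)$ is trivial, then $\Gamma$ embeds in $G(T)$ if and only if $\Gamma$ is free.
\item If $T$ is abelian, then $\Gamma$ embeds in $G(T)$ if and only if $\Gamma\cong T_0\times F$, with $T_0$ a subgroup of $T$ and $F$ free.
\item The group $\Gamma$ embeds in the smallest ideal of $\beta\N$ if and only if it is free or the direct product of $\Z$ with a free group.
\end{enumerate}
\end{corollary}

\begin{proof}
The set $\beta\N\setminus\N$ is a closed left ideal of $\beta\Z$, so for $T=\Z$ we may choose $M$ inside it. Then $G(\Z)=u\,\beta\N\, u$ is the structure group of $\beta\N$. By \cite{HP} it contains a free group of infinite rank. This free group has trivial center, so it embeds in $G(\Z)/\Z u\cong\bbG$. Thus every countable free group embeds in $\bbG$.

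Now (1) follows from Theorems \ref{thm:decomposition} and \ref{thm:free}. For (2), the projection of a countable subgroup of $T\times\bbG$ to $\bbG$ has free image and central kernel, so the subgroup is the direct product of the two. Finally, a subgroup of the smallest ideal of $\beta\N$ with identity $v$ lies in $v\,\beta\N\, v\cong G(\Z)$, so (3) follows from (2).
\end{proof}

\begin{corollary}
Let $T$ be abelian. Two elements of $G$ either commute or form a basis of a free group of rank two. Moreover, the abstract lower central series $(G_d)_{d\ge1}$ of $G$ satisfies $\bigcap_dG_d=\{u\}$.
\end{corollary}

\begin{proof}
If two elements of $T\times\bbG$ do not commute, their projections to $\bbG$ generate a nonabelian free group. Two generators of such a group form a basis, which proves the first claim. If $g\in\bigcap_dG_d$, then countably many elements suffice to express $g$ as a product of $d$-fold commutators for every $d$. They generate a group of the form $T_0\times F$. This group is residually nilpotent by Magnus's theorem, so $g=u$.
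\end{proof}

\subsection{Commutators and regionally proximal relations}
Assume that $T$ is abelian. We recall the objects involved in the questions of \cite{AD}. The group $G$ carries the $\tau$-topology, in which Ellis groups are closed. The groups $\Gtau{d}$ form the decreasing sequence defined by $\Gtau{1}=G$ and $\Gtau{d+1}=\mathrm{cl}_\tau[\Gtau{d},G]$. One says that $G$ is \emph{$d$-step $\tau$-topologically nilpotent on $X$} if $\Gtau{d+1}x=\{ux\}$ for all $x\in X$. The relation $R_d^\tau(X)$ consists of pairs $(x,vgx)$ with $v\in J(M)$ and $g\in\Gtau{d+1}$, where now $M$ ranges over all minimal left ideals and $G$ is a suitable maximal subgroup of $M$.

There are $\tau$-closed normal subgroups $H(G)$ and $D$ of $G$ with the following property \cite[Propositions 5.4 and 5.5]{AD}. If a minimal system has Ellis group $A$, then its maximal equicontinuous and maximal distal factors have Ellis groups $AH(G)$ and $AD$. Finally, $\RP^{[d]}(X)$ is a closed invariant equivalence relation whose quotient, the maximal factor of order $d$, is distal \cite{SY}.

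Question 3.13 of \cite{AD} asks whether a minimal system on which $G$ is $d$-step $\tau$-topologically nilpotent must be a proximal extension of a system of order $d$. Question 4.9 asks whether $R_d^\tau=\RP^{[d]}$ always holds. It is also asked there whether $\Prox(X)$ is an equivalence relation when $G$ is abelian on $X$, and whether $H(G)\subseteq\Gtau{2}$. All four answers are negative.

\begin{theorem}\label{thm:questions}
Let $T$ be a countably infinite abelian group, let $X$ be as in Theorem \ref{thm:rigid}, and let $d\geq1$. Then:
\begin{enumerate}
\item $G$ is $d$-step $\tau$-topologically nilpotent on $X$, but $X$ is not a proximal extension of a distal system;
\item $R_d^\tau(X)\neq\RP^{[d]}(X)$;
\item $\Prox(X)$ is not an equivalence relation;
\item neither $H(G)$ nor $D$ is contained in $\Gtau{2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x_0\in uX$ and $A=\GG(X,x_0)$. By Theorem \ref{thm:decomposition}, $uX=Tx_0$ and $G=Tu\times A$. Since $A$ is $\tau$-closed and $G/A$ is abelian, $\Gtau{2}\subseteq A$. The group $A$ fixes $Tx_0$ pointwise, so $gx=gux=ux$ for all $g\in\Gtau{2}$ and $x\in X$.

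Any distal factor of $X$ is the image of $uX$. It is therefore countable, compact and minimal, hence finite. A proximal factor map is injective on the infinite set $uX$. This proves (1). It also proves (4), because $AH(G)$ and $AD$ have finite index in $G$ while $A$ has infinite index.

The first paragraph applies to every choice of $M$ and $u$. So each pair in $R_d^\tau(X)$ has the form $(x,vx)$ with $v$ an idempotent, and is proximal. On the other hand, $\RP^{[d]}(X)\not\subseteq\Prox(X)$ by (1). This proves (2).

For (3), let $P_0$ be the $G_\delta$ set of points proximal to $x_0$. Every $x$ is proximal to $ux\in Tx_0$, so $X=\bigcup_{t\in T}tP_0$. By Baire's theorem, $P_0$ is comeager in some nonempty open set $U$. Choose $t\neq1$ with $tU\cap U\neq\emptyset$. Then $P_0\cap tP_0\neq\emptyset$, so some point is proximal to both $x_0$ and $tx_0$. But $(x_0,tx_0)$ is a minimal pair of distinct points, and hence is not proximal.
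\end{proof}

In particular, the group $D$ cannot be omitted from the description of $\RP^{[d]}$ in \cite[Theorem 5.10]{AD}.

\begin{thebibliography}{99}

\bibitem{Alvarez} A.~\'Alvarez, \emph{On higher order regionally proximal relations and topological characteristic factors for group actions}, arXiv:2605.02304.

\bibitem{AD} A.~\'Alvarez and S.~Donoso, \emph{Cube structures of the universal minimal system, nilsystems and applications}, arXiv:2502.17667.

\bibitem{Auslander} J.~Auslander, \emph{Minimal flows and their extensions}, North-Holland Math. Stud. 153, 1988.

\bibitem{BDP} N.~Bitar, S.~Donoso and S.~Petite, \emph{Non-determinism in group actions and topological minimal self-joinings}, arXiv:2609.26479.

\bibitem{BLR} M.~Boyle, D.~Lind and D.~Rudolph, \emph{The automorphism group of a shift of finite type}, Trans. Amer. Math. Soc. 306 (1988).

\bibitem{Ellis} R.~Ellis, \emph{Lectures on topological dynamics}, Benjamin, 1969.

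\bibitem{EGS} R.~Ellis, S.~Glasner and L.~Shapiro, \emph{Proximal-isometric flows}, Adv. Math. 17 (1975).

\bibitem{FTV} J.~Frisch, O.~Tamuz and P.~Vahidi Ferdowsi, \emph{Strong amenability and the infinite conjugacy class property}, Invent. Math. 218 (2019).

\bibitem{FKS} H.~Furstenberg, H.~Keynes and L.~Shapiro, \emph{Prime flows in topological dynamics}, Israel J. Math. 14 (1973).

\bibitem{GTWZ} E.~Glasner, T.~Tsankov, B.~Weiss and A.~Zucker, \emph{Bernoulli disjointness}, Duke Math. J. 170 (2021).

\bibitem{Higman} G.~Higman, \emph{Almost free groups}, Proc. London Math. Soc. (3) 1 (1951).

\bibitem{HP} N.~Hindman and J.~Pym, \emph{Free groups and semigroups in $\beta\N$}, Semigroup Forum 30 (1984).

\bibitem{HS} N.~Hindman and D.~Strauss, \emph{Algebra in the Stone--\v Cech compactification}, 2nd ed., de Gruyter, 2012.

\bibitem{HKM} B.~Host, B.~Kra and A.~Maass, \emph{Nilsequences and a structure theorem for topological dynamical systems}, Adv. Math. 224 (2010).

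\bibitem{RS} J.~Rhodes and B.~Steinberg, \emph{Closed subgroups of free profinite monoids are projective profinite groups}, Bull. London Math. Soc. 40 (2008).

\bibitem{SY} S.~Shao and X.~Ye, \emph{Regionally proximal relation of order $d$ is an equivalence one for minimal systems and a combinatorial consequence}, Adv. Math. 231 (2012).

\bibitem{Steinberg} B.~Steinberg, \emph{Maximal subgroups of the minimal ideal of a free profinite monoid are free}, Israel J. Math. 176 (2010).

\bibitem{SWW} D.~Sullivan, B.~Weiss and J.~D.~M.~Wright, \emph{Generic dynamics and monotone complete $C^*$-algebras}, Trans. Amer. Math. Soc. 295 (1986).

\bibitem{Weiss} B.~Weiss, \emph{Multiple recurrence and doubly minimal systems}, Contemp. Math. 215 (1998).

\bibitem{Zel97} Y.~Zelenyuk, \emph{Finite groups in $\beta\N$ are trivial}, Semigroup Forum 55 (1997).

\bibitem{Zel11} Y.~Zelenyuk, \emph{Ultrafilters and topologies on groups}, de Gruyter, 2011.

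\bibitem{Zucker} A.~Zucker, \emph{Minimal flows with arbitrary centralizer}, Ergodic Theory Dynam. Systems 42 (2022).

\end{thebibliography}

\end{document}
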